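\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}\newcommand{\HH}{\mathrm H}\newcommand{\II}{\mathrm I}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\dil}{dil}\DeclareMathOperator{\rate}{rate}

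\begin{document}
\title[Actions of $S$-arithmetic lattices in arbitrary dimension]{Actions of $p$-adic and $S$-arithmetic lattices on manifolds of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every action by $C^{1+\theta}$-diffeomorphisms of a lattice in a higher rank simple $p$-adic group on a compact manifold preserves a Riemannian metric. No dimension bound and no invariant measure are assumed. This gives the optimal dimension below which all actions are finite. More generally, if an $S$-arithmetic group has a higher rank $p$-adic factor, then every such action of a uniform irreducible lattice virtually extends to a finite cover of the Archimedean factor.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Gonen Cohen \cite{GC1} recently carried the strategy of Brown, Fisher and Hurtado \cite{BFH} over to $p$-adic groups. The main theorem of \cite{GC1} concerns an irreducible lattice in a product of simple $p$-adic groups whose largest rank is $r\ge2$. It says that $C^1$-actions on compact manifolds are finite in dimension less than $r$, and in dimension $r$ if a volume form is preserved. That paper also asks whether non-isometric actions exist in any dimension at all. We show that there are none as soon as the derivatives are H\"older continuous.

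Manifolds are connected and have no boundary, and $0<\theta<1$ is arbitrary. Let $S$ be a finite set of places of $\Q$, let $\mathbb G_p$ be a connected semisimple $\Q_p$-group for each $p\in S$, and put $G=\prod_{p\in S}\mathbb G_p(\Q_p)$. We always assume that the ranks of the $\mathbb G_p$ add up to at least $2$ and that $\Gamma\le G$ is a uniform irreducible lattice. Uniformity is automatic if $\infty\notin S$. The simple factors of $G$ then share an absolute type. We write $d(G)$ for the least codimension of a proper subalgebra in the compact simple Lie algebra of that type.

\begin{mainthm}\label{A}
Suppose that $\infty\notin S$ and that some simple factor of $G$ has rank at least $2$. Let $M$ be a compact manifold of any dimension and $\alpha:\Gamma\to\Diff^{1+\theta}(M)$ a homomorphism. Then
\begin{itemize}
\item $\alpha(\Gamma)$ preserves a continuous Riemannian metric, which can be taken smooth if the action is smooth;
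\item if $\dim M<d(G)$, then $\alpha(\Gamma)$ is finite.
\end{itemize}
\end{mainthm}

This is a consequence of a superrigidity theorem in which real factors are allowed. By Margulis' Arithmeticity Theorem, $\Gamma$ is virtually an $S$-arithmetic subgroup of a simply connected, absolutely almost simple group $\mathbb H$ over a number field $\mathbb K$. Let $G_\infty=\prod_{\nu\mid\infty}\mathbb H(\mathbb K_\nu)$. This is a connected Lie group, and it is compact when $\infty\notin S$.

\begin{mainthm}\label{B}
Suppose that some non-Archimedean simple factor of $G$ has rank at least $2$. Let $M$ be a compact manifold and $\alpha:\Gamma\to\Diff^{1+\theta}(M)$ a homomorphism. Then there are a connected finite cover $L$ of $G_\infty$, a finite index subgroup $\Gamma'\le\Gamma$ with a lift $\Gamma'\to L$, and a continuous homomorphism $L\to\Diff^1(M)$ extending $\alpha|_{\Gamma'}$. If $\alpha$ is smooth, this is a continuous homomorphism into $\Diff^\infty(M)$.
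\end{mainthm}

The dynamical part of the proof does not need a factor of higher rank.

\begin{mainthm}\label{C}
Suppose that $\infty\notin S$; all simple factors of $G$ may have rank $1$. Then every $C^{1+\theta}$-action $\alpha$ of $\Gamma$ on a compact manifold has uniform subexponential growth of derivatives: $\log\sup_y\|D_y\alpha(\gamma)\|=o(|\gamma|)$, where $|\gamma|$ is the word length.
\end{mainthm}

Three cases are not settled here. H\"older continuity is used in an essential way, so the problem remains open for actions that are only $C^1$. We do not treat non-uniform lattices. Finally, when all factors have rank $1$ we obtain Theorem~\ref{C} but no invariant metric.

\subsection{\normalfont\textit{Brief history}}
Zimmer conjectured that smooth measure preserving actions of higher rank $p$-adic lattices factor through compact groups. Lee and Miller \cite{LM} have just proved this, and theirs is the closest result to Theorem~\ref{A}. They show that an action of a group with property (T) is isometric if it preserves a probability measure and a measurable metric, and is of class $C^k$ with $k\ge10\lfloor\dim M/4\rfloor+9$. Their application to $p$-adic lattices therefore assumes an invariant measure and excludes rank $1$ factors. Without an invariant measure, the best result we know of in the setting of Theorem~\ref{A} is the bound $\dim M<r$ of \cite{GC1}. Our proof does not use \cite{LM}.

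The dimension bounds in \cite{BFH,BDZ,GC1} come from invariance principles. These show that a measure is invariant under a root group if suitable Lyapunov exponents vanish, or are not proportional to the root \cite{BRHW}. Our main contribution is Theorem~\ref{invariance}, an invariance principle for totally disconnected root groups that has no hypothesis on the exponents.

\subsection{\normalfont\textit{Dimension numerology}}
The bound in Theorem~\ref{A} is sharp up to passing to a finite index subgroup. Indeed, such a subgroup is dense in $G_\infty$, which has a homogeneous space of dimension $d(G)$. For $\mathrm{SL}_n(\Q_p)$ with $n\ge5$ the critical dimension rises from $r=n-1$ to $2n-2$. For split $E_8$ it rises from $8$ to $112$.

Let $v(G)$ be the least codimension of a proper subalgebra in a non-compact simple factor of the Lie algebra of $G_\infty$, with $v(G)=\infty$ if there is no such factor. When finite, it is attained by a parabolic subalgebra \cite{St}.

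\begin{cor}\label{cor}
In the setting of Theorem~\ref{B}, $\alpha(\Gamma)$ preserves a continuous Riemannian metric if $\dim M<v(G)$, and is finite if $\dim M<\min\{v(G),d(G)\}$.
\end{cor}

For these lattices and in this regularity, this is \cite[Conjecture 1]{GC1}.

\subsection{\normalfont\textit{Groups of $\Q$-points}}
It is conjectured in \cite{GC2} that $C^1$-actions of $\mathbb G(\Q)$ virtually extend to $\mathbb G(\R)$, and a result of this kind in low dimension is announced there. We prove the following case.

\begin{mainthm}\label{D}
Let $\mathbb G$ be a simply connected, absolutely almost simple $\Q$-group of absolute rank at least $2$, with $\mathbb G(\R)$ compact. Every $C^{1+\theta}$-action of $\mathbb G(\Q)$ on a compact manifold $M$ agrees on a finite index subgroup with a continuous homomorphism $\mathbb G(\R)\to\Diff^1(M)$.
\end{mainthm}

\section{Proof outline}\label{outline}

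We begin by reducing to Theorems~\ref{B} and~\ref{C}.

\begin{proof}[Proof of Theorem~\ref{A} and Corollary~\ref{cor} assuming Theorem~\ref{B}]
Orbits of $L$ have dimension at most $\dim M$. So the non-compact simple factors of $L$ act trivially if $\dim M<v(G)$, and the compact ones do if $\dim M<d(G)$. In the first case the image of $L$ is compact. Averaging a metric over this image, and then over $\Gamma/\Gamma'$, gives an invariant metric. If both inequalities hold, $\alpha(\Gamma')$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D} assuming Theorem~\ref{B}]
Choose a prime $p$ at which $\mathbb G$ splits. The group $\mathbb G(\R)$ is simply connected, so the action $\alpha$ agrees with a continuous $\rho:\mathbb G(\R)\to\Diff^1(M)$ on a finite index subgroup $\Gamma'$ of $\mathbb G(\Z[1/p])$. For $\gamma\in\mathbb G(\Q)$, the identity $\alpha(\gamma)\rho(g)\alpha(\gamma)^{-1}=\rho(\gamma g\gamma^{-1})$ holds on the dense subgroup $\Gamma'\cap\gamma^{-1}\Gamma'\gamma$, and hence on $\mathbb G(\R)$. So $\gamma\mapsto\rho(\gamma)^{-1}\alpha(\gamma)$ is a homomorphism. Its kernel is infinite, and has finite index by the Normal Subgroup Theorem.
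\end{proof}

The remaining statements are insensitive to finite index. By arithmeticity \cite[Theorem IX.1.11]{Ma} we may change notation so that
\[
G=G_\infty\times\prod_{\nu\in T}G_\nu,\qquad G_\nu=\mathbb H(\mathbb K_\nu).
\]
Here $T$ is a finite set of finite places where $\mathbb H$ is isotropic, and $\Gamma\le\mathbb H(\mathbb K)$ is a torsion-free $T$-arithmetic group. The space $B=G/\Gamma$ is compact, with Haar probability measure $m_B$. The facts (F1)--(F4) that we use about these groups are listed in Section~\ref{groups}.

Let $M^\alpha=(G\times M)/\Gamma$ be the suspension. Fix $w\in T$ and a special maximal compact subgroup $K\le G_w$. Since $K$ acts freely on $B$, there is a $K$-equivariant Borel section $\sigma:B\to G$ with relatively compact image. Write $g\sigma(b)=\sigma(gb)\gamma(g,b)$ and $f_{g,b}=\alpha(\gamma(g,b))$. Then $M^\alpha$ is identified with $B\times M$, with the action
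\begin{equation}\label{skew}
g(b,y)=(gb,f_{g,b}(y)).
\end{equation}
As $g$ ranges over a compact set, $f_{g,b}$ takes finitely many values. For $g\in K$ it is the identity. We follow the three steps of \cite{BFH,GC1}.

\subsection*{Step 1: Uniform subexponential growth of derivatives}
Let $|g|$ be the word length on $G_w$ for a compact generating set.

\begin{theo}\label{subexp}
For every $w\in T$ and $\eps>0$ there is $C$ such that $\|D_yf_{g,b}\|\le Ce^{\eps|g|}$ for all $g\in G_w$, $b\in B$ and $y\in M$.
\end{theo}

Theorem~\ref{C} follows: there $G_\infty$ is compact, and $\gamma\in\Gamma$ acts on the fiber over $e\Gamma$ by $\alpha(\gamma)$.

Let $SM^\alpha$ be the compact bundle of rays tangent to the fibers of $M^\alpha$. A continuous fiberwise metric defines a continuous cocycle $\dil(g,[v])=\log(\|Dg\,v\|/\|v\|)$ on it. For a probability measure $\mu$ on $SM^\alpha$ put $\lambda_\mu(g)=\int\dil(g,\cdot)\,d\mu$. This is a homomorphism on the stabiliser of $\mu$.

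\begin{prop}\label{averaging}
Suppose that Theorem~\ref{subexp} fails for $w$. Then there are a subgroup $Z\cong\Z^2$ of $G$ and a $Z$-invariant probability measure $\mu$ on $SM^\alpha$ such that:
\begin{enumerate}
\item $\mu$ projects to $m_B$, and $\lambda_\mu$ is non-zero on $Z\cap G_w$;
\item $G_w$ is generated by closed subgroups $U$, each of which is normalised by $Z$, contracted by some $a\in Z$, and centralised by some $s\in Z$ that is ergodic for $m_B$.
\end{enumerate}
\end{prop}

We state the invariance principle abstractly, because it will be applied twice.

\begin{theo}\label{invariance}
Let $\Z^2=\langle a,s\rangle$ act by automorphisms on a second countable, totally disconnected, locally compact group $U$, with $s$ acting trivially. Let $U_0\le U$ be a compact open subgroup such that the groups $U_n=a^{-n}U_0a^n$, $n\in\Z$, increase with $n$, have union $U$, and have trivial intersection.

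Let $B$ be a standard Borel space and $M$ a compact manifold. Consider a Borel action of $\Z^2\ltimes U$ on $B\times M$ of the form \eqref{skew}, such that
\begin{itemize}
\item $U$ acts freely on $B$, and $f_{u,b}$ is the identity for $u\in U_0$;
\item the diffeomorphisms $f_{g,b}$, for $g\in\{a^{\pm1},s^{\pm1}\}$ and $b\in B$, are bounded in $C^{1+\theta}$.
\end{itemize}
Let $\mu$ be a $\Z^2$-invariant probability measure on $B\times M$, with projection $\nu$ to $B$. If almost every $s$-ergodic component of $\nu$ is $U$-invariant, then so is almost every $s$-ergodic component of $\mu$.
\end{theo}

The idea is as follows. If $\mu$ were not $U$-invariant, some real coordinate along the stable manifolds of $a$ would carry information about the position along $U$. Using $s$, we show that the joint displacements in these two directions form a closed subgroup of $U\times\R$. Such a subgroup is a product near the identity, and this prevents the real coordinate from carrying any information.

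\begin{proof}[Proof of Theorem~\ref{subexp}]
Multiplying by a circle, we may assume $m=\dim M\ge2$. Suppose that the theorem fails, and take $\mu,U,a,s$ from Proposition~\ref{averaging}. Put $U_0=\bigcap_{n\ge0}a^{-n}(K\cap U)a^n$. Every element of $U$ is conjugate into $K$, so $U$ acts freely on $B$. Apply Theorem~\ref{invariance} to the image of $\mu$ in $M^\alpha=B\times M$.

A Borel orthonormal frame field on $M$ identifies $SM^\alpha$ with $M^\alpha\times S^{m-1}$. The fiber maps are given by bounded matrices and are trivial for $u\in U_0$. A second application of the theorem, now with base $M^\alpha$, shows that $\mu$ is $U$-invariant. Thus $\mu$ is $G_w$-invariant and $\lambda_\mu:G_w\to\R$ is a non-zero homomorphism. This contradicts (F1).
\end{proof}

\subsection*{Step 2: Strong property (T)}
Now let $G_w$ have rank at least $2$. We use the theorem of Lafforgue \cite{La} and Liao \cite{Li} in the following form. Let $\varrho$ be a strongly continuous representation of $G_w$ on a closed subspace $E$ of an $L^q$-space, $1<q<\infty$, with $\log\|\varrho(g)\|=o(|g|)$. Then there is a projection $P$ onto the invariant vectors that commutes with $\varrho$ and is a norm limit of operators $\varrho(\psi)$, with $\psi\in C_c(G_w)$ and $\int\psi=1$.

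\begin{lem}\label{positive}
There is a compactly supported probability measure $\tau$ on $G_w$ such that $\|\varrho(\tau)^n-P\|\to0$ exponentially fast.
\end{lem}

\begin{proof}
Choose a $K$-bi-invariant $\psi$ as above such that $\varrho(\psi)$ has norm less than $1$ on $\ker P$. Write $\psi=\sum t_i\tau_i$, where the $\tau_i$ are the uniform probability measures on finitely many double cosets, including $K$ itself, and $\sum t_i=1$. Let $\tau$ be the mean of the $\tau_i$.

The $\varrho(\tau_i)$ generate a commutative unital Banach algebra of operators on $(\ker P)^K$, and each has spectral radius at most $1$. A character of modulus $1$ on $\varrho(\tau)$ would be equal to $1$ on every $\varrho(\tau_i)$, and hence on $\varrho(\psi)$. This is impossible, so $\varrho(\tau)$ has spectral radius less than $1$ on $\ker P$.
\end{proof}

\begin{prop}\label{closure}
The closure of $\{(\gamma_\infty,\alpha(\gamma)):\gamma\in\Gamma\}$ in $G_\infty\times\Diff^1(M)$ is a Lie group that maps onto $G_\infty$ with compact kernel. If $\alpha$ is smooth, this group maps continuously into $\Diff^\infty(M)$.
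\end{prop}

\begin{proof}
For $|g|=n$, the map $f_{g,b}$ is a composition of $n$ maps from a fixed finite set. By Theorem~\ref{subexp}, every consecutive block of this composition has derivative bounded by $\Lambda=Ce^{\eps n}$. By the chain rule, the H\"older constant of $Df_{g,b}$ is $O(n\Lambda^3)$. So the $C^{1+\theta}$-norms of the maps $f_{g,b}^{\pm1}$ grow subexponentially.

Let $W$ be the Sobolev--Slobodeckij space $W^{\theta/2,q}$ of symmetric $2$-tensors on $M$, with $q>2\dim M/\theta$. It is a closed subspace of an $L^q$-space, and it embeds in a H\"older space. A diffeomorphism $f$ acts on $W$ with norm bounded polynomially in the $C^{1+\theta}$-norms of $f^{\pm1}$. Hence Lemma~\ref{positive} applies to $E=L^q(B,W)$ with $(\varrho(g)\omega)(gb)=(f_{g,b})_*\omega(b)$.

Let $\omega_0$ be a fixed smooth metric and put $\omega=P\omega_0$. For almost every $b$, the tensors $(\varrho(\tau)^n\omega_0)(b)$ converge uniformly and exponentially fast to $\omega(b)$. They are also bounded below by $e^{-o(n)}\omega_0$. So $\omega(b)$ is positive definite. The map $\Omega(\sigma(b)\gamma)=\alpha(\gamma)^*\omega(b)$ is $G_w$-invariant. It descends to a measurable map from $G'=G/G_w$ to the metrics in $W$, with $\Omega(g\gamma)=\alpha(\gamma)^*\Omega(g)$ almost everywhere.

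By Lusin's theorem, $\Omega$ is continuous on a compact set $Q\subset G'$ of positive measure. The set $Q\cap Qg^{-1}$ has positive measure for all $g$ in a neighbourhood $O$ of the identity. So if $\gamma$ projects into $O$, then $\alpha(\gamma)$ belongs to the set $\mathcal I$ of distance preserving bijections between metrics in the compact family $\Omega(Q)$. By the Arzel\`a--Ascoli theorem, $\mathcal I$ is compact in $\Homeo(M)$. It consists of $C^1$-diffeomorphisms, because distance preserving bijections between H\"older Riemannian metrics are $C^1$ \cite{CH,Ta}.

Let $L'$ be the closure of $\Gamma$ in $G'\times\Homeo(M)$. By the above and (F2), $L'$ is locally compact, maps onto $G'$ with compact kernel, and acts by $C^1$-diffeomorphisms. The map $L'\to\Diff^1(M)$ is a Borel homomorphism of Polish groups, so it is continuous. Its kernel $N$ can be viewed as a closed normal subgroup of $G'$.

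A locally compact group acting effectively on $M$ by $C^1$-diffeomorphisms is a Lie group \cite[\S5.2]{MZ}. So $L'/N$ is a Lie group, and so is its quotient $G'/N$. A continuous homomorphism from $G_\nu$ to a Lie group has open kernel, and is trivial by (F1). Thus $N$ contains $G_\nu$ for all $\nu\in T\setminus\{w\}$. Dividing $L'$ by these factors gives the first assertion.

If $\alpha$ is smooth, the chain rule gives subexponential growth of every $C^k$-norm. The same proof then runs with $W=W^{k,q}$ and $\Diff^k(M)$, since isometries between metrics with H\"older derivatives of order $k-1$ are $C^k$ \cite{Ta}.
\end{proof}

\subsection*{Step 3: Margulis superrigidity}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $L$ be the identity component of the group in Proposition~\ref{closure}, and let $C$ be the compact kernel of $L\to G_\infty$. After passing to finite index we have $\Gamma\le L$, and every finite index subgroup of $\Gamma$ is dense in $L$. By (F4), the adjoint representation of $L$ factors through $G_\infty$. So $C$ is central, and the universal covering map $\widetilde G_\infty\to G_\infty$ lifts to a homomorphism $\iota:\widetilde G_\infty\to L$.

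Let $\widetilde\Gamma$ be the preimage of $\Gamma$ in the perfect group $\widetilde G=\widetilde G_\infty\times\prod G_\nu$. It is a uniform lattice, and so is finitely generated. Let $\chi:\widetilde\Gamma\to\R$ be a homomorphism. Composing $\chi$ with the return cocycle and integrating over $B$ gives a homomorphism $\widetilde G\to\R$ that equals $\chi$ on the central subgroup $\pi_1(G_\infty)$. So $\chi$ factors through $\Gamma$, and it vanishes by (F3). Thus $\widetilde\Gamma$ has finite abelianisation.

It follows that the homomorphism $\widetilde\Gamma\to C$, $\tilde\gamma\mapsto\iota(\tilde\gamma_\infty)^{-1}(\gamma_\infty,\alpha(\gamma))$, has finite image. In particular $\iota(\pi_1(G_\infty))$ is finite, so $\iota(\widetilde G_\infty)$ is a finite cover of $G_\infty$ and is closed in $L$. It also contains a finite index subgroup of $\Gamma$. Therefore it equals $L$.
\end{proof}

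\subsection*{Paper outline}
It remains to prove Proposition~\ref{averaging} and Theorem~\ref{invariance}. The first is proved in Sections~\ref{groups} and~\ref{avsection}, and the second in Sections~\ref{smooth} and~\ref{invsection}.

\section{$S$-arithmetic groups}\label{groups}

The following facts can be found in Chapters I, II and VIII of \cite{Ma}.

\begin{itemize}
\item[(F1)] For $\nu\in T$, every proper normal subgroup of $G_\nu$ is finite and central. The group $G_\nu$ is generated by the unipotent radicals of any two opposite proper parabolic subgroups.
\item[(F2)] If $G_\nu$ is a non-compact simple factor of $G$, possibly Archimedean, then $G_\nu\Gamma$ is dense in $G$ by strong approximation. Hence, by the Howe--Moore theorem, every element of $G_\nu$ that generates an unbounded subgroup is mixing for $m_B$.
\item[(F3)] Infinite normal subgroups of $\Gamma$, and of $\mathbb H(\mathbb K)$, have finite index.
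\item[(F4)] Every finite dimensional real representation of $\Gamma$ agrees on a finite index subgroup with a continuous representation of $G_\infty$.
\end{itemize}

Let $p$ be the prime below $w$. Let $A\le G_w$ be the free abelian group of values at $p$ of the cocharacters of a maximal split torus. By the Cartan decomposition, $G_w=K'AK'$ for a compact set $K'$. Each root defines a homomorphism $\beta:A\to\Z$ such that $z\in A$ acts on the root space by $p^{\beta(z)}$.

For $z\in G$ let $G_z^+=\{g:z^{-n}gz^n\to e\text{ as }n\to\infty\}$. The next lemma is Margulis' thickening argument.

\begin{lem}\label{horo}
Let $z$ lie in a split torus of a simple factor of $G$ and generate an unbounded subgroup. Then $m_B$ is the only probability measure on $B$ invariant under $z$ and $G_z^+$.
\end{lem}

\begin{proof}
Let $\nu$ be such a measure. Let $P^-$ be the group of $g\in G$ for which $\{z^ngz^{-n}\}_{n\ge0}$ is bounded. Let $\tau$ be the normalised Haar measure on a small neighbourhood of $e$ in $P^-$. Since $P^-G_z^+$ is open and $\nu$ is $G_z^+$-invariant, $\tau*\nu$ is absolutely continuous. By mixing,
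\[
(z^n\tau z^{-n})*\nu=z^n_*(\tau*\nu)\longrightarrow m_B.
\]
As the neighbourhood shrinks, the left side tends to $\nu$ uniformly in $n\ge0$.
\end{proof}

\section{Non-zero Lyapunov exponent and the averaging argument}\label{avsection}

We average along unipotent groups as in \cite{BFH,GC1}. The groups are chosen in an order that ends with a full horospherical subgroup, so Ratner's theorems are not needed.

\begin{lem}\label{onestep}
Let $\mu$ be a probability measure on $SM^\alpha$ invariant under an element $s$ and a subgroup $V$. Let $R$ be an amenable group that centralises $s$ and normalises $V$. Then there is a probability measure $\mu'$ invariant under $s$, $V$ and $R$, with $\lambda_{\mu'}(s)=\lambda_\mu(s)$.
\end{lem}

\begin{proof}
For $g\in R$ we have $\dil(s,gx)-\dil(s,x)=\dil(g,sx)-\dil(g,x)$. So $R$ preserves the compact convex set of $s$- and $V$-invariant probability measures $\mu'$ with $\lambda_{\mu'}(s)=\lambda_\mu(s)$. By amenability it fixes one of them.
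\end{proof}

\begin{proof}[Proof of Proposition~\ref{averaging}]
Fix a basis of $A$. By the Cartan decomposition and submultiplicativity, there is an element $a_0$ of the basis, or the inverse of one, such that $\frac1n\max\dil(a_0^n,\cdot)$ has a positive limit. Take a limit of the uniform measures on maximising orbit segments. It is an $a_0$-invariant measure $\mu$ with $\lambda_\mu(a_0)>0$.

Suppose first that $G_w$ has rank $1$. Then $G$ has another non-compact simple factor. Choose $a_1$ in it as in Lemma~\ref{horo}, and put $Z=\langle a_0,a_1\rangle$. Apply Lemma~\ref{onestep} with $s=a_0$ and $R=\langle a_1\rangle G_{a_1}^+$. Then (1) follows from Lemma~\ref{horo}. For (2), take the groups $G^+_{a_0}$ and $G^+_{a_0^{-1}}$, with $s=a_1$.

Now let $G_w$ have rank at least $2$, and let $Z$ be generated by $a_0$ and another basis element. By Lemma~\ref{onestep} we may assume that $\mu$ is $Z$-invariant. The non-zero restrictions of roots to $Z$ span the plane $\operatorname{Hom}(Z,\R)$. They lie on $2n$ rays, which come in opposite pairs, and $n\ge2$. For a set $I$ of at most $n-1$ consecutive rays, let $V_I$ be the unipotent group generated by the corresponding root groups.

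Suppose that $\mu$ is $ZV_I$-invariant, that $\lambda_\mu|_Z\ne0$, and that $|I|\le n-2$. The two rays adjacent to $I$ are linearly independent; if $I$ is empty, use any two consecutive rays. So one of them, say $\rho$, is not proportional to $\lambda_\mu|_Z$. Choose $s\in Z$ with $\rho(s)=0$ and $\lambda_\mu(s)\neq0$. The solvable group $ZV_{\{\rho\}}$ centralises $s$. It also normalises $V_I$, since a sum of vectors on $\rho$ and on a ray of $I$ lies strictly between these two rays. Lemma~\ref{onestep} therefore lets us replace $I$ by $I\cup\{\rho\}$.

Starting from the empty set, we reach $|I|=n-1$. Then $I$ consists of all the rays in an open half-plane, so $V_I=G_z^+$ for some non-trivial $z\in Z$. Lemma~\ref{horo} gives (1). The groups $V_{\{\rho\}}$ satisfy (2), by (F1) and (F2).
\end{proof}

\section{Facts from smooth dynamics}\label{smooth}

For the rest of the paper we work in the setting of Theorem~\ref{invariance}, and other notation from earlier sections is no longer in force. By ergodic decomposition we may assume that $\mu$ is $\Z^2$-ergodic.

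\subsection{Adapted frames}
Let $\lambda_1\le\dots\le\lambda_m$ be the fiberwise Lyapunov exponents of $a$, where $m=\dim M$. Let $\widehat M$ be the orthonormal frame bundle of $M$. Derivatives, followed by the Gram--Schmidt process, lift the action to $X=B\times\widehat M$. Let $\pi:X\to B$ be the projection. In the frames $x$ and $gx$, the derivative of $g$ is an upper triangular matrix $D(g,x)$. We write its diagonal entries as $e^{c_i(g,x)}$; each $c_i$ is an additive cocycle.

The filtration of tangent vectors by their forward growth rate under $a$ is $\Z^2$-invariant. By amenability, $\mu$ has an invariant ergodic lift to $X$ carried by frames whose flags refine this filtration. We call the lift $\mu$ as well. By Oseledets' theorem,
\begin{equation}\label{regular}
c_i(a^n,x)=n\lambda_i+o(n)\qquad\text{almost everywhere.}
\end{equation}

Embed $\widehat M$ in a Euclidean space. For $x,y\in X$, let $\hat d(x,y)$ be the distance between their $\widehat M$-coordinates, and let $d(x,y)$ be the distance between their foot points in $M$. We scale so that $d\le\hat d$.

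Let $\eta_n=a^{-n}\eta_0$ be the partition of $X$ into preimages of $U_n$-orbits. If $y\in\eta_0(x)$, then each of $a,s,s^{-1}$ acts on the fibers of $x$ and $y$ by the same diffeomorphism, and the two images again share an atom of $\eta_0$.

Let $y\in\eta_0(x)$ be close to $x$. In the exponential chart defined by the frame $x$, the foot point of $y$ is a vector $v(x,y)\in\R^m$. The flag of $y$ is spanned by the columns of $\mathrm{Id}+w(x,y)$, for a strictly lower triangular matrix $w(x,y)$. We have $|v|=d$ and $|v|+|w|\asymp\hat d$. For $g\in\{a,s,s^{-1}\}$ and nearby $y,z\in\eta_0(x)$, Taylor's formula gives
\begin{align}
v(gx,gy)&=D(g,x)v(x,y)+O(d(x,y)^{1+\theta}),\label{E1}\\
w(ax,ay)&=D'(x)w(x,y)+O(|w(x,y)|^2+d(x,y)^\theta),\label{E2}\\
v(x,z)&=v(x,y)+v(y,z)+O\big((\hat d(x,y)+d(y,z))\,d(y,z)\big),\label{E3}\\
c_i(g,y)&=c_i(g,x)+O(\hat d(x,y)^\theta).\label{E4}
\end{align}
Here $D'(x)$ is conjugation by $D(a,x)$ on matrices modulo upper triangular ones. It is a triangular cocycle whose exponents are $\lambda_j-\lambda_i\ge0$, for $j>i$.

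\subsection{Exponential convergence}

\begin{lem}\label{pesin}
There is $\kappa>0$ with the following property. For every small $\eps>0$ there are $\delta,C>0$ and a measurable function $\ell\ge1$ with $\ell(ax)\le e^\eps\ell(x)$ such that, for almost every $x$, every $y\in\eta_0(x)$ and every $N\ge1$, the conditions
\[
\hat d(a^nx,a^ny)\le\delta\,\ell(a^nx)^{-1/\theta}\quad(0\le n\le N),\qquad \hat d(a^Nx,a^Ny)\le e^{-7\eps N/\theta}
\]
imply that $\hat d(a^nx,a^ny)\le C\ell(x)^2(e^{-2\kappa n}+Ne^{-\eps N})$ for $0\le n\le N$.
\end{lem}

\begin{proof}
Choose $\chi>0$ such that every negative $\lambda_i$ is at most $-3\chi$, and let $\eps<\theta\chi/6$. Split $\R^m=E^-_x\oplus E^+_x$ into the Oseledets spaces with negative and with non-negative exponents. We use Lyapunov norms \cite{BP} for $D$ and $D'$, which satisfy $|\cdot|\le\|\cdot\|\le\ell(x)|\cdot|$ for some $\ell$ as in the statement, together with
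\[
\|Dv^-\|\le e^{-2\chi}\|v^-\|,\qquad\|Dv^+\|\ge e^{-\eps}\|v^+\|,\qquad\|D'w\|\ge e^{-\eps}\|w\|.
\]
We take $\|v\|=\max(\|v^-\|,\|v^+\|)$.

Put $v_n=v(a^nx,a^ny)$ and $w_n=w(a^nx,a^ny)$. The error in \eqref{E1} has Lyapunov norm $O(\delta^\theta\|v_n\|)$. Let $\delta$ be small. If $\|v_n^+\|\ge\|v_n^-\|$, the same inequality holds at time $n+1$, and $\|v_{n+1}\|\ge e^{-2\eps}\|v_n\|$. If the inequality fails at time $n+1$, then it fails at time $n$, and $\|v_{n+1}\|\le e^{-\chi}\|v_n\|$. Since $\|v_0\|\le1$, we obtain
\[
|v_n|\le e^{-\chi n}+e^{2\eps N}\|v_N\|\le e^{-\chi n}+\ell(x)e^{-4\eps N/\theta}.
\]
By \eqref{E2}, $\|w_n\|\le e^{2\eps}\big(\|w_{n+1}\|+C\ell(a^{n+1}x)|v_n|^\theta\big)$. Therefore
\[
\|w_n\|\le e^{2\eps N}\|w_N\|+C\ell(x)\sum_{j=n}^{N-1}e^{3\eps(j+1)}|v_j|^\theta .
\]
Inserting the bound on $|v_j|$ proves the lemma with $\kappa=\theta\chi/4$.
\end{proof}

We identify equivalence relations with partitions, not necessarily measurable. Two of them are regarded as equal if they agree after a null set of points is discarded. Identities involving pairs of related points are understood in the same way.

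Let $\cE$ be the partition into $s$-ergodic components. Define the \emph{stable relation} $\cW$ by declaring that $y\in\cW(x)$ if
\[
y\in\cE(x),\qquad\pi y\in U\pi x,\qquad\hat d(a^nx,a^ny)\to0\text{ exponentially as }n\to\infty.
\]
It is $\Z^2$-invariant. For such a pair, Lemma~\ref{pesin} applies to $(a^{n_0}x,a^{n_0}y)$ for every $N$, provided that $\eps$ is a small rational number and $n_0$ is large. Letting $N\to\infty$ gives
\begin{equation}\label{uniform}
\hat d(a^nx,a^ny)=O_{x,y}(e^{-2\kappa n}).
\end{equation}

\subsection{Affine coordinates}
The next lemma refines the filtration by strong stable manifolds, as used in \cite{LY}, into steps of dimension one.

\begin{lem}\label{filtration}
Let $k$ be the number of negative exponents. There are $\Z^2$-invariant equivalence relations $\cW_0\subset\dots\subset\cW_k=\cW$ with the following properties. If $y\in\cW_0(x)\cap\eta_0(x)$, then $d(x,y)=0$. For $1\le i\le k$ and $c=c_i$, there are a Borel function $h:\cW_i\to\R$ vanishing exactly on $\cW_{i-1}$, and a Borel additive cocycle $\Delta:\cW_i\to\R$, such that for $g\in\Z^2$
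\begin{equation}\label{affine}
\begin{gathered}
h(x,z)=h(x,y)+e^{\Delta(x,y)}h(y,z),\qquad h(gx,gy)=e^{c(g,x)}h(x,y),\\
\Delta(gx,gy)=\Delta(x,y)+c(g,x)-c(g,y).
\end{gathered}
\end{equation}
Moreover, $\Delta(a^nx,a^ny)\to0$ as $n\to\infty$.
\end{lem}

\begin{proof}
For a sequence $t=(t_n)$ put $\rate(t)=\limsup\frac1n\log|t_n|$. Suppose that $t_{n+1}=e^{c_j(a,a^nx)}t_n+r_n$ with $\rate(r)\le\sigma$. Variation of constants and \eqref{regular} show that $\rate(t)\le\max(\lambda_j,\sigma)$. If $\sigma<\lambda_j$, they also show that $e^{-c_j(a^n,x)}t_n$ converges. In that case $\rate(t)=\lambda_j$ if the limit is non-zero, and $\rate(t)\le\sigma$ otherwise.

Let $(x,y)\in\cW$ and $v_n=v(a^nx,a^ny)$, with coordinates $v_n^j$. If $v_n=0$ for large $n$, we say that the pair has \emph{index} $0$. Otherwise $-\infty<\rate(v)<0$, and we put $\sigma=(1+\theta)\rate(v)$. The index is then the largest $i$ with $\rate(v^i)>\sigma$.

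Apply the first paragraph to the coordinates of \eqref{E1}. Since $D$ is triangular, we find that $\rate(v^i)=\lambda_i$ and that $e^{-c_i(a^n,x)}v_n^i$ has a non-zero limit. Descending induction gives $\rate(v^j)\le\lambda_i$ for $j<i$. Hence $\rate(v)=\lambda_i$, and $i\le k$.

Let $\cW_i$ be the set of pairs of index at most $i$. For $i\ge1$, the above shows that $\cW_i$ is described by the conditions
\[
\rate(v)\le\lambda_i,\qquad\rate(v^j)<\lambda_i\quad\text{for all }j>i.
\]
It also shows that $h(x,y)=\lim e^{-c_i(a^n,x)}v_n^i$ exists on $\cW_i$ and vanishes exactly on $\cW_{i-1}$. By \eqref{E4}, the limit $\Delta(x,y)=\lim\,(c_i(a^n,y)-c_i(a^n,x))$ exists and has the stated properties.

For pairs in $\cW_i$, the errors in \eqref{E1} and \eqref{E3} along the $a$-orbit have rate less than $\lambda_i$. So \eqref{E3} shows that $\cW_i$ is an equivalence relation and gives the first identity in \eqref{affine}. Likewise \eqref{E1} gives the invariance of $\cW_i$ and the second identity.
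\end{proof}

\section{Proof of Theorem~\ref{invariance}: The invariance principle}\label{invsection}

The use of the ergodic components of a singular element $s$ goes back to Katok and Spatzier \cite{KS}. The treatment of zero exponents in Proposition~\ref{top} is in the spirit of Ledrappier and Young \cite{LY}.

\subsection{Partitions and information}
We write $\cA\prec\cB$ if $\cB$ refines $\cA$. For any partition $\cR$, let $\E[\,\cdot\mid\cR]$ be the orthogonal projection onto the $L^2$-functions that are constant on atoms off a null set. Entropy $\HH$ and mutual information $\II$ are only used for measurable partitions, and $\|\cdot\|$ now denotes the $L^2$-norm. We put $\cP_j^k=\bigvee_{n=j}^ka^{-n}\cP$.

A \emph{test function} is a $U_0$-invariant Borel function $\phi:B\to[-1,1]$ that has mean zero on every $U_1$-orbit. We regard it as a function on $X$. A partition $\cR$ is \emph{full} if $\E[\phi\mid\eta_1\vee\cR]=0$ for all test functions $\phi$. The hypothesis of Theorem~\ref{invariance} implies that $\cE$ is full. Our goal is to show that $\cW_0$ is full.

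Let $q=[U_1:U_0]$. Fix a Borel partition $B_1,\dots,B_q$ of $B$ such that each $B_l$ meets each $U_1$-orbit in exactly one $U_0$-orbit. Every test function is a combination of the functions $1_{B_l}-1/q$, with $U_1$-invariant coefficients bounded by $1$. For test functions, Pinsker's inequality gives
\begin{equation}\label{pinsker}
\|\E[\phi\mid\cA\vee\cB]-\E[\phi\mid\cA]\|^2\le2\,\II(\eta_0;\cB\mid\cA).
\end{equation}

\begin{lem}\label{info}
Let $\cA\succ\eta_1$ be measurable with $a^{-1}\cA\prec\cA$, and let $\cQ$ be finite. Then
\[
\sum_{n\in\Z}\II(\eta_0;a^{-n}\cQ\mid\cA)\le\HH(\cQ)\qquad\text{and}\qquad\II(\eta_0;\cQ_{-\infty}^\infty\mid\cA)\le\HH(\cQ).
\]
\end{lem}

\begin{proof}
Since $\eta_0\prec a\cA$, the $n$-th term is at most $\HH(\cQ\mid a^n\cA)-\HH(\cQ\mid a^{n+1}\cA)$, and these bounds telescope. Applying the first inequality to $\cQ_{-j}^{j+N}$ gives $(N+1)\,\II(\eta_0;\cQ_{-j}^j\mid\cA)\le(N+2j+1)\HH(\cQ)$. Let $N\to\infty$ and then $j\to\infty$.
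\end{proof}

A measurable partition $\xi\succ\eta_0$ is \emph{admissible} if $a^{-1}\xi\prec\xi$. We then put $\xi_L=a^{-L}\xi$. The \emph{tail} $\xi_\infty$ has atoms $\bigcup_L\xi_L(x)$. By the reverse martingale theorem, $\E[\phi\mid\eta_1\vee\xi_L]\to\E[\phi\mid\eta_1\vee\xi_\infty]$. Recall that a measurable partition has a \emph{selector}: a measurable map $\sigma$, defined off a null set, that chooses one point from each atom.

\begin{lem}\label{admissible}
Each $\cW_i$ is the tail of an admissible partition $\xi$ such that $\xi_{-L}$ increases to the partition into points as $L\to\infty$.
\end{lem}

\begin{proof}
Let $\mathcal D_n$ be the partition of $X$ according to the $\widehat M$-coordinate, by dyadic cubes of side $2^{-\lfloor\kappa n/\log2\rfloor}$. Translate the dyadic grid by a generic vector. By Fubini's theorem and the Borel--Cantelli lemma, for almost every $x$ and all large $n$, the point $a^nx$ is at distance at least $n^{-2}e^{-\kappa n}$ from the boundary of its cube in $\mathcal D_n$. By \eqref{uniform}, the partition
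\[
\xi=\eta_0\vee\cE\vee\bigvee_{n\ge0}a^{-n}\mathcal D_n
\]
has tail $\cW$. Also $\xi_{-L}\succ\eta_{-L}\vee\mathcal D_L$, and these partitions separate points.

For $\cW_i$ we use $\xi\vee\cW_i$, which is measurable by descending induction. Indeed, if $\sigma$ is a selector for $\xi\vee\cW_i$, then $\xi\vee\cW_{i-1}$ is its join with the level sets of $x\mapsto h(\sigma x,x)$.
\end{proof}

We will also lift relations to compact extensions. Let $\tau$ be a Borel cocycle on $\cR$ with values in a compact metrisable abelian group $C$. The \emph{lift} of $\cR$ to $X\times C$ relates $(x,t)$ to $(y,t+\tau(x,y))$ for $y\in\cR(x)$. Let $\xi\succ\cR$ be measurable, with selector $\sigma$. The map $(x,t)\mapsto(x,t-\tau(\sigma x,x))$ preserves the product measure, and carries the lift of $\xi$ to the product of $\xi$ with the partition into points. So the lift of $\xi$ is measurable, and gives functions on $X$ the same conditional expectations as $\xi$. We keep the same symbols for lifts.

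\subsection{The stable relation}

\begin{prop}\label{top}
The relation $\cW$ is full.
\end{prop}

\begin{proof}
Fix a test function $\phi$ and a small $\eps>0$, and take $\ell,\delta$ from Lemma~\ref{pesin}. Choose $\ell_0$ such that $X_\eps=\{\ell\le\ell_0\}$ has measure at least $1-\eps$.

We use a partition $\cP$ as in Ma\~n\'e \cite{Mn}. One atom is $X\setminus X_\eps$. The points of $X_\eps$ with first return time $r$ are divided into $e^{O(r)}$ sets of $\hat d$-diameter at most $e^{-C'r}$. The return time is integrable, so $\HH(\cP)<\infty$. On atoms of $\eta_0$, the map $a$ is uniformly Lipschitz for $d^\theta+\hat d$. So for large $C'$, the first condition of Lemma~\ref{pesin} holds for every $N$ whenever $x\in X_\eps$ and $y\in(\eta_0\vee\cP_0^\infty)(x)$.

Put $\zeta_n=\eta_n\vee\cE$. By the chain rule and martingale convergence,
\begin{align*}
\sum_{L=1}^N\II(\eta_0;\cP_L^\infty\mid\zeta_1)&=\II(\eta_0;\cP_N^\infty\mid\zeta_N)\le\II(\eta_0\vee\cP_0^{N-1};\cP_N^\infty\mid\zeta_N)\\
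&=\sum_{j=0}^{N-1}\big(\HH(\eta_0\vee\cP\mid\zeta_1\vee\cP_1^j)-\HH(\eta_0\vee\cP\mid\zeta_1\vee\cP_1^\infty)\big)=o(N).
\end{align*}
Fix $L\ge1$ with $\II(\eta_0;\cP_L^\infty\mid\zeta_1)\le\eps$, and put $\cA=\zeta_1\vee\cP_L^\infty$.

For large $N$, choose a finite partition $\cQ$ of $\hat d$-diameter at most $e^{-14\eps N/\theta}$ with $\HH(\cQ)\le C_0\eps N$. Here $C_0$ depends only on $m$ and $\theta$. By Lemma~\ref{info}, there is $N'\in[N,2N]$ with $\II(\eta_0;a^{-L-N'}\cQ\mid\cA)\le C_0\eps$. Put $\cB_N=\cA\vee a^{-L-N'}\cQ$. Since $\cE$ is full, \eqref{pinsker} gives
\[
\|\E[\phi\mid\cB_N]\|^2\le2(C_0+1)\eps .
\]

Let $J_N$ be the relatively independent self-coupling of $\mu$ over $\cB_N$. Pass to a subsequence that converges to a coupling $J$ on all products of $L^2$-functions. For $J_N$-almost every $(x,y)$ we have $y\in\zeta_1(x)$. If also $a^Lx\in X_\eps$, Lemma~\ref{pesin} gives
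\[
\hat d(a^{L+n}x,a^{L+n}y)\le C\ell_0^2(e^{-2\kappa n}+2Ne^{-\eps N})\qquad(0\le n\le N).
\]
These conditions pass to the limit, because $(F\times F)_*J_N\to(F\times F)_*J$ weakly for every Borel map $F$ into a compact metric space. So with $J$-probability at least $1-\eps$, the points $x$ and $y$ share an atom of $\eta_1\vee\cW$. For $\bar\phi=\E[\phi\mid\eta_1\vee\cW]$ we obtain
\begin{align*}
\|\bar\phi\|^2=\int\bar\phi(y)\phi(y)\,dJ&\le\int\bar\phi(x)\phi(y)\,dJ+2\eps\\
&=\lim_N\langle\bar\phi,\E[\phi\mid\cB_N]\rangle+2\eps\le\sqrt{2(C_0+1)\eps}+2\eps .
\end{align*}
Since $\eps$ was arbitrary, $\bar\phi=0$.
\end{proof}

\subsection{Lipschitz approximation}
The next lemma says that the information about $U$ carried by a real coordinate is already visible at finite precision.

\begin{lem}\label{lipschitz}
Let $(Y,a)$ be an invertible measure preserving extension of $(X,a)$, and let $\cS$ be the tail of an admissible partition $\xi$ of $Y$. Let $c(a^n,x)$ be a real cocycle such that $c(a,\cdot)$ is bounded and constant on atoms of $\cS$, and $\frac1nc(a^n,\cdot)$ tends to a negative constant. Let $h:\cS\to\R$ be a Borel additive cocycle with $h(ax,ay)=e^{c(a,x)}h(x,y)$, and put $\cS'=\{h=0\}$.

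Then for every test function $\phi$, the function $\E[\phi\mid\eta_1\vee\cS']$ is an $L^2$-limit of functions $F:Y\to[-1,1]$ that satisfy, for some constant $C_F>0$,
\begin{equation}\label{lip}
|F(x)-F(y)|\le C_F|h(x,y)|\qquad\text{whenever }y\in(\eta_1\vee\cS)(x).
\end{equation}
\end{lem}

\begin{proof}
Lift $\cS$ to $Y\times(\R/\Z)^\Z$ by the cocycle $(h(a^nx,a^ny))_{n\in\Z}$, and let $a$ act on the second factor by $(at)_n=t_{n+1}$. Represent $\R/\Z$ by $[0,1)$. Let $\xi_L^j$ be the refinement of the lift of $\xi_L$ in which $(x,t)$ and $(y,t')$ remain related only if
\[
t'_n=t_n+h(a^nx,a^ny)\quad\text{holds in $\R$ for all }n\ge j.
\]
A selector shows that $\xi_L^j$ is measurable, and we have $a\xi_L^j=\xi_{L-1}^{j-1}$. As $j\to-\infty$, the partitions $\xi_L^j$ increase to the lift of $\xi_L\vee\cS'$, because $c(a^j,x)\to+\infty$.

On an atom of $\xi_L^0$ we have $|h|<1$. Since $c(a,\cdot)$ is bounded, this atom contains a uniformly bounded number of atoms of $\xi_L^{-1}$. So the numbers $e_L=\HH(\xi_L^{-1}\mid\xi_L^0)$ are bounded. They are non-decreasing in $L$, and we call their limit $e_\infty$.

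Fix $L\ge1$ and put $\cA^j=\eta_1\vee\xi_L^j$. Let $l<j\le0$. Then
\[
\eta_0\vee\cA^j\prec\xi_0^j,\qquad\eta_0\vee\cA^{j-1}\prec a\cA^j,\qquad\cA^l\vee a\cA^j=a\cA^{l+1}.
\]
It follows that
\begin{align*}
\HH(\cA^l\mid\eta_0\vee\cA^j)&=\HH(\cA^{j-1}\mid\eta_0\vee\cA^j)+\HH(\cA^l\mid\eta_0\vee\cA^{j-1})\\
&\ge\HH(\xi_0^{j-1}\mid\xi_0^j)+\HH(a\cA^{l+1}\mid a\cA^j)=e_{-j}+\HH(\cA^{l+1}\mid\cA^j).
\end{align*}
Subtracting this from $\HH(\cA^l\mid\cA^j)$ gives
\[
\II(\eta_0;\cA^l\mid\cA^j)\le\HH(\cA^l\mid\cA^{l+1})-e_{-j}\le e_\infty-e_{-j}.
\]
This bound does not depend on $l$ or $L$. Apply \eqref{pinsker}, let $l\to-\infty$, and then let $L\to\infty$. The function $F_j=\lim_L\E[\phi\mid\eta_1\vee\xi_L^j]$ satisfies
\[
\|F_j-\E[\phi\mid\eta_1\vee\cS']\|^2\le2(e_\infty-e_{-j}).
\]
The average $F(x)=\int F_j(x,t)\,dt$ satisfies the same bound, which tends to $0$ as $j\to-\infty$.

Let $y\in(\eta_1\vee\cS)(x)$. The values of $F_j$ at $(x,t)$ and at the related point $(y,t')$ agree unless $t_n+h(a^nx,a^ny)\notin[0,1)$ for some $n\ge j$. Hence
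\[
|F(x)-F(y)|\le2|h(x,y)|\sum_{n\ge j}e^{c(a^n,x)}.
\]
The sum is finite, and it is constant on atoms of $\cS$. Setting $F=0$ where the sum exceeds a large constant gives \eqref{lip}.
\end{proof}

\subsection{Making $s$ isometric}
Fix $1\le i\le k$, and put $\cR=\cW_i$ and $\cR'=\cW_{i-1}$. Let $c,h,\Delta$ be as in Lemma~\ref{filtration}, and let $\xi$ be the partition for $\cR$ from Lemma~\ref{admissible}. \emph{Assume that $\cR$ is full.} Fix a test function $\phi$ and put $\bar\phi=\E[\phi\mid\eta_1\vee\cR']$.

For a measurable function $\varphi$, the identities \eqref{affine} remain true for the \emph{rescaled} data
\begin{gather*}
\tilde h(x,y)=e^{\varphi(x)}h(x,y),\qquad\tilde\Delta(x,y)=\Delta(x,y)+\varphi(x)-\varphi(y),\\
\tilde c(g,x)=c(g,x)+\varphi(gx)-\varphi(x).
\end{gather*}

\begin{lem}\label{coboundary}
If $\bar\phi\ne0$, there is a rescaling on $X$ with $\tilde c(s,\cdot)=0$.
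\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{tight}
\lim_{T\to\infty}\ \sup_{n\in\Z}\int_{\{c(s^n,\cdot)>T\}}\bar\phi^2\,d\mu=0 .
\end{equation}
Fix $\eps>0$ and let $R>3\sup|c(a,\cdot)|$. Let $\Z^2$ act on $Y=X\times\R/R\Z$ by $g(x,r)=(gx,r+c(g,x))$. Lift $\cR$ by the cocycle $-\Delta$; the lift is $\Z^2$-invariant by \eqref{affine}. Regard $r$ as a function $Y\to[0,R)$, and rescale by $\varphi=-r$.

Now $\tilde\Delta$ takes values in $R\Z$. The function $\tilde c(a,\cdot)$ takes values in $\{0,\pm R\}$, and it vanishes outside a set of measure $O(1/R)$. Let $\cQ$ be its partition into level sets, and fix $R$ so large that $4\HH(\cQ)\le\eps^2$. Put
\[
\cF=\cQ_{-\infty}^\infty,\qquad\cF_n=\cF\vee s^{-n}\cF .
\]
By \eqref{pinsker}, joining $\cF$ or $\cF_n$ to a partition $\cA$ as in Lemma~\ref{info} changes the conditional expectation of $\phi$ by at most $\eps$ in norm. Passing to the limit, the same is true for $\eta_1\vee\cR'$ in place of $\cA$.

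We claim that $\tilde\Delta=0$ on $\cS=\cR\vee\cF$. On $\cS$ the function $\tilde\Delta$ is $a$-invariant, so
\[
\tilde\Delta(x,y)=r(a^jy)-r(a^jx)+o(1)\qquad(j\to\infty).
\]
The sums $c(a^j,x)$ tend to $-\infty$ in steps smaller than $R/3$, so $r(a^jx)\in[R/3,2R/3]$ infinitely often. Hence $|\tilde\Delta(x,y)|<R$, which proves the claim.

So $\tilde h$ is additive on $\cS$, and Lemma~\ref{lipschitz} applies. It gives $F$ satisfying \eqref{lip} for $\tilde h$, with $\|F-\bar\phi\|\le2\eps$.

Since $\cR$ is full, we can fix $L\ge1$ such that $\|\E[\phi'\mid\eta_1\vee\xi_L]\|\le\eps$ for all test functions $\phi'$. Indeed, it is enough to control the $q$ functions $1_{B_l}-1/q$. Put $\cB_n=s^{-n}(\eta_1\vee\xi_L)\vee\cF_n$. As $\phi\circ s^{-n}$ is a test function, we have $\|\E[\phi\mid\cB_n]\|\le2\eps$ for every $n$.

Let $Z=\{\tilde c(s^n,\cdot)>T\}$. On $\cR\vee\cF_n$ both $\tilde\Delta(x,y)$ and $\tilde\Delta(s^nx,s^ny)$ vanish. So by \eqref{affine}, $Z$ is a union of atoms of $\cR\vee\cF_n$. Using a selector, write $\tilde h(x,y)=\psi(y)-\psi(x)$ on atoms of $\xi_L\vee\cF$. For $x\in Z$ and $y\in\cB_n(x)$ we get
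\[
|F(x)-F(y)|\le C_Fe^{-T}\big(|\psi(s^nx)|+|\psi(s^ny)|\big).
\]
Consequently
\[
\int_Z\big|F-\E[F\mid\cB_n]\big|\le2\int\min(2,C_Fe^{-T}|\psi|),
\]
which is at most $\eps$ for large $T$, independently of $n$. The function $1_Z\bar\phi$ is constant on atoms of $\eta_1\vee\cR'\vee\cF_n$. Combining the estimates gives
\[
\int_Z\bar\phi^2\le\int_Z\bar\phi\phi+\eps\le\int_ZF\phi+3\eps\le\int_Z\E[F\mid\cB_n]\,\phi+4\eps\le6\eps .
\]
Since $|\tilde c-c|<R$, this proves \eqref{tight}.

Choose a set $X_*$ of measure $t>0$ on which $|\bar\phi|$ is bounded away from zero. By \eqref{tight}, there is $T>0$ with $\mu(X_*\cap\{c(s^n,\cdot)>T\})\le t^2/4$ for all $n\in\Z$. As $c(s^{-n},s^nx)=-c(s^n,x)$, it follows that
\[
\mu\{|c(s^n,\cdot)|\le T\}\ge\mu(X_*\cap s^{-n}X_*)-t^2/2 .
\]
The Ces\`aro limit of the right side is at least $t^2/2$. Apply the mean ergodic theorem to the map $(x,r)\mapsto(sx,r+c(s,x))$ of $X\times\R$ and the indicator function of $X\times[-T,T]$. We obtain a non-zero invariant function $\Phi\in L^2(X\times\R)$.

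Let $-\varphi(x)$ be the least median of $|\Phi(x,r)|^2dr$, wherever this measure is non-zero. Then $\tilde c(s,\cdot)=0$ on an $s$-invariant set $X_1$ of positive measure. The function $\varphi\circ a^n+c(a^n,\cdot)$ has the same property on $a^{-n}X_1$. These $s$-invariant sets cover $X$ by ergodicity, so we can patch the solutions together.
\end{proof}

\subsection{No small subgroups}

\begin{prop}\label{step}
If $\cR=\cW_i$ is full, then so is $\cR'=\cW_{i-1}$.
\end{prop}

\begin{proof}
Suppose that $\bar\phi\ne0$ for some test function $\phi$, and rescale by the function $\varphi$ of Lemma~\ref{coboundary}.

\emph{The coordinate $\tilde h$ is additive.}
Since $a$ and $s$ commute, $\tilde c(a,\cdot)$ is $s$-invariant. It is therefore constant on atoms of $\cR$. Subtracting an $s$-invariant function from $\varphi$, we may assume that $\varphi$ has least median $0$ on each $s$-ergodic component. The same is then true of $\varphi\circ a$, so $|\tilde c(a,\cdot)|\le\sup|c(a,\cdot)|$. The Birkhoff averages of $\tilde c(a,\cdot)$ still tend to $\lambda_i<0$.

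By \eqref{affine}, $\tilde\Delta$ is $a$-invariant. Thus
\[
\tilde\Delta(x,y)=\Delta(a^nx,a^ny)+\varphi(a^nx)-\varphi(a^ny).
\]
If $x$ and $y$ are conditionally independent over $\xi_L$, the right side tends to $0$ in probability, because $\xi_{L-n}$ increases to the partition into points. As $\tilde\Delta$ is a cocycle, it vanishes on $\cR$ after a null set is discarded. So $\tilde h$ is additive, and Lemma~\ref{lipschitz} applies with $\cS=\cR$.

\emph{The displacements form a group.}
Define $u(x,y)\in U$ by $\pi y=u(x,y)\pi x$, and put $\Xi=(u,\tilde h):\cR\to U\times\R$. Then $\Xi(x,z)=\Xi(y,z)\Xi(x,y)$ and $\Xi(sx,sy)=\Xi(x,y)$.

Let $\mu^L_x$ denote the conditional measures on atoms of $\xi_L$. Choose a conull set $X'$ such that, for all $x\in X'$ and all $L$, we have $\mu_x^L(X')=1$ and the support of $\Xi(x,\cdot)_*\mu^L_x$ contains the identity. For $x\in X'$ this support is the closure of $\Xi(x,\xi_L(x)\cap X')$. Hence
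\[
\Lambda_x=\overline{\Xi(x,\cR(x)\cap X')}
\]
depends measurably on $x$, and for almost every $x$ it is unchanged when $X'$ is replaced by a smaller conull set. It follows that $\Lambda_{sx}=\Lambda_x$, and that $\Lambda_{ax}$ is the image of $\Lambda_x$ under $(u,t)\mapsto(aua^{-1},e^{\tilde c(a,x)}t)$.

Since $\cR$ refines $\cE$, we have $\Lambda_y=\Lambda_x$ for $y\in\cR(x)$. We also have $\Lambda_x=\Lambda_y\,\Xi(x,y)$. So $\Lambda_x$ contains the identity and is preserved under right translation by a dense subset of itself. It is therefore a closed subgroup of $U\times\R$.

\emph{The group is a product.}
The group $\Lambda^0=\Lambda_x\cap(U_0\times\R)$ has closed projection to $\R$, so this projection is discrete or equal to $\R$. In the second case the projection is an open map, so $\Lambda^0$ has no compact open subgroup and is not totally disconnected. Its identity component must then be $\{e\}\times\R$. In both cases there is $j\ge1$ such that
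\[
(u,t)\in\Lambda_x,\quad u\in U_0,\quad|t|<1/j\quad\Longrightarrow\quad(u,0)\in\Lambda_x .
\]
By Poincar\'e recurrence, the same $j$ works at $a^nx$ for infinitely many $n\ge0$. Since $a^n$ contracts both coordinates, the implication holds for every $(u,t)\in\Lambda_x$. In particular, $u(x,y)$ lies in the group $V_x=\{u\in U_1:(u,0)\in\Lambda_x\}$ whenever $y\in(\eta_1\vee\cR)(x)$.

The set $Z_l=\{x:V_x\pi x\cap B_l=\emptyset\}$ is thus a union of atoms of $\eta_1\vee\cR$, and it is disjoint from $\pi^{-1}B_l$. Fullness of $\cR$ gives $0=\int_{Z_l}(1_{B_l}-1/q)\,d\mu=-\mu(Z_l)/q$. Hence, for almost every $x$, the group $V_x$ acts transitively on $\Omega=U_0\backslash U_1$.

\emph{Lipschitz functions are orthogonal to $\phi$.}
Let $\mathcal C$ be the set of real functions $\Psi\in L^2(X\times\Omega)$ such that
\[
|\Psi(x,\omega u(x,y))-\Psi(y,\omega)|\le|\tilde h(x,y)|\qquad\text{for all }\omega\in\Omega,\ y\in(\eta_1\vee\cR)(x).
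\]
It is closed, convex, symmetric and $s$-invariant. Put $\Psi_0(x,\omega)=1_{\{\omega=U_0\}}-1/q$, and let $\Psi$ be the point of $\mathcal C$ nearest to $\Psi_0$. By uniqueness, $\Psi$ is $s$-invariant, so $\Psi(y,\cdot)=\Psi(x,\cdot)$ for $y\in\cR(x)$. Letting $\Xi(x,y)$ tend to $(u,0)$ shows that $\Psi(x,\omega u)=\Psi(x,\omega)$ for every $u\in V_x$.

So $\Psi$ does not depend on $\omega$, and it is orthogonal to $\Psi_0$. Since $0\in\mathcal C$, this forces $\Psi=0$. By convexity and symmetry, $\Psi_0$ is then orthogonal to all of $\mathcal C$.

If $F$ satisfies \eqref{lip} for $\tilde h$, the function $(x,\omega)\mapsto F(x)\phi(\omega\pi x)/C_F$ belongs to $\mathcal C$. Its inner product with $\Psi_0$ is $\langle F,\phi\rangle/C_F$, so $\langle F,\phi\rangle=0$. By Lemma~\ref{lipschitz}, $\|\bar\phi\|^2=\langle\bar\phi,\phi\rangle=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{invariance}]
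By Propositions~\ref{top} and~\ref{step}, $\cW_0$ is full. Let $\phi$ be any bounded Borel function on $B$, and let $\phi_j$ be its average over $U_j$. Up to a scalar and composition with a power of $a$, the difference $\phi_{j-1}-\phi_j$ is a test function. So $\E[\phi_{j-1}-\phi_j\mid\eta_j\vee\cW_0]=0$.

Let $\chi$ be a bounded $s$-invariant function on $B\times M$, and let $\psi\in C(M)$. By Lemma~\ref{filtration}, $\chi\psi$ is constant on atoms of $\eta_j\vee\cW_0$ for every $j\le0$. Also $\phi_j\to\phi$ in $L^2(\nu)$ as $j\to-\infty$. Summing over $j\le0$ gives
\[
\int\chi\,\psi\,\phi\,d\mu=\int\chi\,\psi\,\phi_0\,d\mu .
\]
The group $U_0$ acts trivially on the $M$-coordinate. So this identity says that almost every $s$-ergodic component of the original measure on $B\times M$ equals its own average over $U_0$, and is therefore $U_0$-invariant. Since $a$ permutes the components, they are invariant under every $U_n$, and hence under $U$.
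\end{proof}

\end{document}
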